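\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\co}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\sL}{\mathscr L}
\newcommand{\sW}{\mathscr W}
\newcommand{\ug}{\mathfrak g}
\newcommand{\ub}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
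\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}
\title{The locally analytic socle conjecture for potentially semi-stable representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Breuil's locally analytic socle conjecture for definite unitary groups when the Galois representation stays absolutely irreducible over the $p$-cyclotomic tower. We treat the general form of the conjecture: the representation need not be trianguline at $p$, and it may have monodromy there. Nothing is assumed on the residual representation, the size of $p$ or the tame level.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
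We state Breuil's conjecture, review what is known, and then describe our result and its proof.

Let $F/F^+$ be a CM extension in which all places above $p$ split, and let $G$ be a definite unitary group in $n$ variables for $F/F^+$. Fix a non-empty set $\Sigma$ of places of $F^+$ above $p$, and a place $\tilde v$ of $F$ above each $v\in\Sigma$. Put $K:=\prod_{v\in\Sigma}F_{\tilde v}$ and $G_\Sigma:=\GL_n(K)$. An object over $K$ is a family of objects indexed by $\Sigma$, and we drop the index $v$. Let $E/\Q_p$ be finite and large, with ring of integers $\co$. We enlarge $E$ freely.

Fix a compact open subgroup $U=\prod_{v\notin\Sigma}U_v$ and an irreducible algebraic representation $W$ of $\prod_{v|p,\,v\notin\Sigma}G(F^+_v)$. The $p$-adic automorphic forms of level $U$ and weight $W$ form an admissible unitary Banach representation $\widehat S(U,W)$ of $G_\Sigma$. For $\rho:\Gal_F\to\GL_n(E)$, let $\widehat\Pi(\rho)\subset\widehat S(U,W)$ be the Hecke eigenspace of $\rho$. Our normalizations are those of \cite[\S3]{Di}.

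Suppose that $\rho$ is absolutely irreducible and that $\widehat\Pi(\rho)$ has non-zero locally algebraic vectors. Then $\rho_p:=\rho|_{\Gal_K}$ is potentially semi-stable, with Hodge--Tate weights $h_{\sigma,1}<\dots<h_{\sigma,n}$ for each $\sigma:K\to E$. Put $\lambda_{\sigma,i}:=-h_{\sigma,i}+i-1$. Following Breuil, we assume throughout:
\begin{equation}\label{MF}
\text{for each $v\in\Sigma$, the irreducible constituents of $\WD(\rho|_{\Gal_{F_{\tilde v}}})$ are pairwise non-isomorphic.}
\end{equation}
An ordering $\tau=(\tau_1,\dots,\tau_r)$ of these constituents defines a standard parabolic subgroup $P$, with blocks of sizes $n_j=\dim\tau_j$. Write $j(i)$ for the block containing $i\in\{1,\dots,n\}$. Let $\sW^P\subset\prod_\sigma S_n$ be the set of $w$ such that $w\cdot\lambda$ is $P$-dominant.

We call $\tau$ a \emph{refinement} if $\WD(\rho_p)$ has an increasing filtration by Weil--Deligne subrepresentations with graded pieces $\tau_1,\dots,\tau_r$. This filtration gives a flag in $D_{\mathrm{dR}}(\rho_p)$. Let $w^{\alg}(\tau)$ be the element $w\in\sW^P$ such that the Hodge filtration on the $j$-th graded piece of the flag has jumps $\{h_{\sigma,w_\sigma^{-1}(i)}\mid j(i)=j\}$. To a refinement $\tau$ and any $w\in\sW^P$, Breuil attaches an irreducible locally analytic representation $C(w,\tau)$ of $G_\Sigma$ (see \S\ref{sec:C}).

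\begin{conjecture}[{\cite{Br1}, \cite[Conj.~5.3]{Br2}}]\label{conj}
$C(w,\tau)$ embeds in $\widehat\Pi(\rho)_{\an}$ if and only if $w\le w^{\alg}(\tau)$.
\end{conjecture}

The first results concern very regular crystalline $\rho_p$ with $K=\Q_p$, under conditions on $F$, $G$ and $U$ when $n>3$. Breuil \cite{Br2} found one constituent with $w\ne1$ for each critical refinement. Ding \cite[Thm.~4.4]{Di} found one for each maximal parabolic subgroup whose Weyl group does not contain $w^{\alg}(\tau)$.

Later work assumes the Taylor--Wiles hypotheses: $p>2$, $F/F^+$ is unramified, $G$ is quasi-split at the finite places, $U_v$ is hyperspecial at the inert places, and $\overline\rho(\Gal_{F(\zeta_p)})$ is adequate. Under these hypotheses, Breuil, Hellmann and Schraen \cite{BHS} proved the conjecture for generic crystalline $\rho_p$, and Breuil and Ding \cite{BD} proved it for generic potentially crystalline $\rho_p$. Y.~He \cite{He} treated some Steinberg cases, with a further hypothesis on the trianguline variety. Wu \cite{Wu} constructed the companion points in non-regular weight.

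We remove the Taylor--Wiles hypotheses and allow arbitrary monodromy.

\begin{theorem}[cf.\ \S\ref{sec:proof}]\label{main}
If $\rho|_{\Gal_{F(\zeta_{p^\infty})}}$ is absolutely irreducible, then Conj.~\ref{conj} holds.
\end{theorem}

Here $p=2$ is allowed, and $\overline\rho$ may be reducible or even trivial. The hypothesis is automatic for absolutely irreducible $\rho$ in the setting of \cite{Di} (Cor.~\ref{cor}). Thus \cite[Conj.~4.1]{Di} holds for all such $\rho$, for every $n$ and every level.

The theorem falls short of Conj.~\ref{conj} in one case, which we do not settle here: that of a representation induced from a non-trivial extension of $F$ inside $F(\zeta_{p^\infty})$. We make no claim on multiplicities, nor that the $C(w,\tau)$ exhaust the socle.

\subsection*{Patching}
We use Thorne's auxiliary primes \cite{Th}, and patch along an ultrafilter as in Pan \cite{Pan} and Newton--Thorne \cite{NT}. Without residual hypotheses we have no bound for the ranks of the modules being patched. So the limit need not be admissible, and locally analytic methods do not apply to it directly. We observe that each of its infinitesimal truncations becomes isomorphic to an admissible representation once we invert one Hecke operator that does not vanish at $\rho$ (Prop.~\ref{patch}). This suffices to define the completed stalks of a patched eigenvariety.

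\subsection*{Families of Galois representations}
The support of these stalks maps to a variety $X$ of flags with an endomorphism, as in \cite{BHS,BD}. Those papers prove that a local deformation space is formally smooth over $X$, under a genericity condition that excludes monodromy. We need only an upper bound for a relative tangent space (Prop.~\ref{full}). It consists of de Rham deformations, so the Bloch--Kato formula controls it whatever the monodromy is.

\subsection*{Cycles}
We conclude by comparing cycles along Bruhat intervals of length at most two. The idea of this last step is due to \cite{BHS}, and was adapted to parabolic subgroups in \cite{BD}.

\section{Locally analytic representations and Jacquet--Emerton functors}
Fix an ordering $\tau$, not necessarily a refinement. Let $L$ be the Levi subgroup of $P$, with derived group $L^{\mathcal D}$ and centre $Z$. Put $\mathbf G:=\prod_\sigma\GL_{n/E}$. Let $\mathbf B\subset\mathbf P\subset\mathbf G$ be the standard Borel subgroup and the parabolic subgroup given by $P$, with Lie algebras $\ub\subset\fp\subset\ug$. Let $\co^{\fp}$ be the parabolic BGG category with integral weights. It contains the generalized Verma modules $M_P(\mu)$ and their simple quotients $\sL(\mu)$.

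\subsection{The representations $C(w,\tau)$}\label{sec:C}
Let $\pi_\tau$ be the supercuspidal representation of $L$ such that $\pi_\tau\delta_P^{-1/2}|\det|^{(1-n)/2}$ has Langlands parameter $(\tau_1,\dots,\tau_r)$. For $w\in\sW^P$, let $\overline\sL_w$ be the simple module of lowest weight $-(w\cdot\lambda)$. Let $Q\supset P$ be the largest parabolic subgroup of $G_\Sigma$ for which $w\cdot\lambda$ is dominant, and $L_Q$ its Levi subgroup. Using the Orlik--Strauch functors, put
\[
I(w,\tau):=\cF_{\overline P}^{G_\Sigma}\big(\overline\sL_w,\pi_\tau\delta_P^{-1}\big)\cong\cF_{\overline Q}^{G_\Sigma}\big(\overline\sL_w,i_Q(\tau)\big),\qquad i_Q(\tau):=\big(\Ind_{\overline P\cap L_Q}^{L_Q}\pi_\tau\delta_P^{-1}\big)^\infty .
\]
The constituents of $I(w,\tau)$ are the $\cF_{\overline Q}^{G_\Sigma}(\overline\sL_w,\pi')$, for $\pi'$ a constituent of $i_Q(\tau)$ (\cite{OS}, \cite[\S2]{Br1}).

Call $\tau_j$ and $\tau_{j'}$ \emph{linked} if they differ by the twist $|\cdot|^{\pm1}$. By (\ref{MF}) and \cite[\S2]{Ze}, the constituents $\pi'$ correspond to the ways of orienting the linked pairs within the blocks of $Q$. Moreover, if $\tau'$ is a reordering of $\tau$ within these blocks, then $\pi'$ is a quotient of $i_Q(\tau')$ exactly when $\tau'$ induces the orientation of $\pi'$. So $i_Q(\tau)$ has a unique irreducible quotient $\pi_Q(\tau)$. For a refinement $\tau$, it is the generic constituent, and
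\[
C(w,\tau):=\cF_{\overline Q}^{G_\Sigma}\big(\overline\sL_w,\pi_Q(\tau)\big).
\]

\subsection{Jacquet--Emerton functors}
Fix a uniform open pro-$p$ subgroup $H\subset G_\Sigma$. Call an admissible unitary Banach representation $\Pi$ of $G_\Sigma$ \emph{free} if $\Pi|_H\cong\mathcal C(H,E)^{\oplus a}$ for some $a$. Suppose that a complete noetherian semi-local $\co$-algebra $A$ with finite residue fields acts continuously on $\Pi$, commuting with $G_\Sigma$. Fix an $E$-point $x$ of $A$.

Let $\mathcal T$ be the rigid space of characters $\delta=(\delta_j)$ of $L/L^{\mathcal D}=\prod_jK^\times$. By \emph{weight space} we mean the space of characters of a small compact open subgroup of $Z$. Its completed local ring at $1$ is $R:=E[[\kappa]]$, where $\kappa=(\kappa_{\sigma,j})$ and $\kappa_{\sigma,j}$ is the $\sigma$-weight of $\delta_j$. For $w\in\sW^P$ and $N\in\co^{\fp}$, we have representations of $L/L^{\mathcal D}$:
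\[
\mathcal J_w(\Pi):=\Hom_{L^{\mathcal D}}\big(\pi_\tau\otimes\sL_P(w\cdot\lambda),J_P(\Pi_{\an})\big),\qquad
\mathcal J(N,\Pi):=\Hom_{L^{\mathcal D}}\big(\pi_\tau,J_P\Hom_{\ug}(N,\Pi_{\an})\big).
\]
Here $\sL_P(\mu)$ is the algebraic representation of $L$ of highest weight $\mu$. Let $\cM(N,\Pi)$ be the dual of the generalized eigenspace of $\mathcal J(N,\Pi)$ for $x$ and $\delta=1$.

Fix an affinoid neighbourhood $\cW$ of $1$ in $\mathcal T$ consisting of unitary characters. An integral weight $\chi$ of $L/L^{\mathcal D}$ is \emph{$C$-large} (for $w$) if $\langle w\cdot\lambda+\chi,\alpha^\vee\rangle\ge C$ for all simple roots $\alpha$ outside $L$. The next proposition collects known properties (cf.\ \cite{BD}).

\begin{proposition}\label{jac}
Let $\Pi$ be free.

(1) The dual of $\mathcal J_w(\Pi)$ defines a coherent sheaf on $(\Spf A)^{\rig}\times\mathcal T$. Each point of its support has arbitrarily small affinoid neighbourhoods on which the sections are finite projective over an affinoid open of weight space. The completed stalk $\cM_w(\Pi)$ at $(x,1)$ is finite free over $R$, and $\cM_w(\Pi)/(\kappa)=\cM(M_P(w\cdot\lambda),\Pi)$.

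(2) $\cM(N,\Pi)$ is exact in $N$, and is exact on short exact sequences of free representations $\Pi$.

(3) For $C$ large enough, let $\delta\in\cW$ have $C$-large weight $\chi$. Then the generalized $\delta$-eigenvectors of weight $\chi$ in $\mathcal J_w(\Pi)$ come from locally $\sL(w\cdot\lambda+\chi)$-algebraic vectors of $\Pi$.

(4) $\cM(\sL(w\cdot\lambda),\Pi)\neq0$ if and only if $\Hom_{G_\Sigma}(I(w,\tau),\Pi[\fm_x]_{\an})\ne0$.
\end{proposition}

\begin{proof}
(1) For a small compact open $H'\subset L^{\mathcal D}$, the corresponding statement for the $Z$-representation $\Hom_{H'}(\sL_P(w\cdot\lambda),J_P(\Pi_{\an}))$ is the spectral theory of \cite[\S4.2]{Em}; see also \cite{HL} and \cite[\S2.4]{Di}. As $\pi_\tau$ is supercuspidal, it is a finitely generated projective smooth representation of $L^{\mathcal D}$. So, up to a twist, $\mathcal J_w(\Pi)$ is a direct summand of finitely many copies of this space. Finally, $Z\to L/L^{\mathcal D}$ has finite kernel and cokernel.

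(2) The functor $\Hom_\ug(N,\Pi_{\an})$ is exact in $N$ by \cite[Lem.~5.2.5]{BHS}. It is exact in $\Pi$ because the sequences split over $H$. The group $P$ acts smoothly on it, so taking invariants under a compact open subgroup of $P$ is exact. These invariants are functorially a union of Banach spaces on which the Hecke operator of a strictly contracting $z\in Z$ is compact. By Riesz theory, its generalized eigenspaces for non-zero eigenvalues are exact functors, just as for the Borel subgroup in \cite[\S5.2]{BHS}. Now use the projectivity of $\pi_\tau$.

(3) Put $\mu=w\cdot\lambda+\chi$. The kernel of $M_P(\mu)\to\sL(\mu)$ is a quotient of $\bigoplus_\alpha M_P(s_\alpha\cdot\mu)$, over the simple roots outside $L$. So a vector that is not locally algebraic gives an eigenvalue of $z$ on $J_P(\Pi_{\an})$ of valuation $O(1)-\langle\mu,\alpha^\vee\rangle\,\mathrm{val}(\alpha(z))$. For large $C$ this is impossible, since $\Pi$ is unitary.

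(4) Breuil's adjunction \cite[Prop.~4.2]{Br2}, with \cite[\S3.5]{Em}, identifies this $\Hom$ with the eigenspace of $\mathcal J(\sL(w\cdot\lambda),\Pi)$ for $(x,1)$.
\end{proof}

\section{Patching and eigenvarieties}
From now on $\rho$ is as in Thm.~\ref{main}.

\subsection{Notations and preliminaries}\label{sec:prelim}
We use the following facts (see \cite[Thm.~7.2.1]{EGH}, \cite{Ca}, \cite{BCh}). Each automorphic representation of $G$ has a semi-simple Galois representation $\rho'$ with $\rho'^c\cong\rho'^\vee\varepsilon^{1-n}$, where $\varepsilon$ is the cyclotomic character. It is unramified at the unramified places prime to $p$, and de Rham with the expected weights above $p$. At split places it satisfies local-global compatibility up to Frobenius semi-simplification.

Since $\rho$ is irreducible, it comes from a cuspidal representation of $\GL_n/F$. Hence it is pure, and at every finite place it is \emph{generic}: $\Hom(\WD,\WD(1))=0$. The polarization extends $\ad\rho$ to a representation $\ad$ of $\Gal_{F^+}$. We have $H^0(F^+,\ad)=H^0(F^+,\ad(1))=0$, and $\dim H^0(F^+_v,\ad)=n(n-1)/2$ for $v|\infty$. Put $h^0:=\dim H^0(K,\ad)$. Genericity and the Bloch--Kato formula give
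\begin{equation}\label{BK}
\dim H^1_g(K,\ad)=h^0+\dim\mathbf G/\mathbf B .
\end{equation}

The next lemma is a variant of results of Kisin and Wang-Erickson \cite{WE}. Determinants are understood in the sense of \cite{Ch}.

\begin{lemma}\label{closure}
Let $\cG$ be a topologically finitely generated profinite group, $k$ a $p$-adic field, and $\Gal_k\to\cG$ a continuous homomorphism. Let $A$ be a reduced $\co$-flat complete noetherian local ring with finite residue field, carrying a continuous determinant of $\cG$. For a closed point $z$ of $\Spec A[1/p]$, let $\rho_z$ be the associated semi-simple representation of $\cG$. Suppose that, on a Zariski dense set of $z$, $\rho_z|_{\Gal_k}$ has fixed Hodge--Tate weights and is semi-stable over a fixed finite extension $k'$.

(1) The same holds at every $z$.

(2) Let $a\in A[1/p]$ and $g\in W_k$. If $a(z)=\tr(g\,|\WD(\rho_z))$ on the dense set, then this holds at every $z$.

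(3) If $\rho_z$ is absolutely irreducible, its deformations to the artinian quotients of the local ring at $z$ are de Rham.
\end{lemma}

\begin{proof}
For (1) and (2), pass to a finite cover of an irreducible component. We may then assume that $A$ is a normal domain and that the determinant comes from a semi-simple representation over $\mathrm{Frac}(A)$. Let $\mathcal E$ be the $A$-algebra generated by the image of $\cG$. Its trace form is non-degenerate. So $\mathcal E$ is finite over $A$, and embeds continuously in the product of the $\End(\rho_z)$ over the dense set. By compactness, every finite quotient of $\mathcal E$ is a subquotient of a lattice in a semi-stable representation of $\Gal_{k'}$, with weights in a fixed interval.

Choose an $\mathcal E$-stable finite $A$-lattice in the representation, and blow up $\Spec A$ to make its strict transform locally free. By Liu's theorem on limits of torsion semi-stable representations \cite{Liu}, all its fibres at closed points in characteristic $0$ are semi-stable over $k'$. By \cite[Thms.~B and C]{BC}, the weights are locally constant on the rigid generic fibre, and $\tr(g\,|\WD)$ is an analytic function there. This function is bounded, by weak admissibility. It descends to the connected normal space $(\Spf A)^{\rig}$, so it lies in $A[1/p]$ by \cite[\S7.3]{dJ}. This proves (1) and (2).

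For (3), apply (1) and \cite[Thm.~B]{BC} to a reduced affinoid neighbourhood of $z$ on which the determinant comes from a representation.
\end{proof}

\subsection{Auxiliary primes}
The primes and level structures of this subsection are those of \cite{Th}. Let $S$ be a finite set of finite places of $F^+$ containing those above $p$, those ramified in $F$, and those where $U_v$ is not hyperspecial. Let $\mathrm{Sel}\subset H^1(\Gal_{F^+,S},\ad)$ consist of the classes that vanish at $\Sigma$ and lie in $H^1_g$ at the other places above $p$. Let $\mathrm{Sel}^*\subset H^1(\Gal_{F^+,S},\ad(1))$ be the dual Selmer group. By genericity, the places of $S$ prime to $p$ contribute nothing to the Greenberg--Wiles formula, which gives
\begin{equation}\label{GW}
d:=\dim\mathrm{Sel}^*=\dim\mathrm{Sel}+h^0+\dim\mathbf G/\mathbf B .
\end{equation}

\begin{lemma}\label{gamma}
There are $\gamma_1,\dots,\gamma_d\in\Gal_{F(\zeta_{p^\infty})}$ with $\rho(\gamma_i)$ semi-simple, and eigenprojectors $e_i$ of $\rho(\gamma_i)$, such that the forms $c\mapsto\tr(e_ic(\gamma_i))$ are a basis of the dual of $\mathrm{Sel}^*$.
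\end{lemma}

\begin{proof}
Such forms vanish on coboundaries. It suffices to find one that does not vanish on a given class $c\ne0$. Let $\Gamma'\subset\Gal_F$ be the kernel of $\rho\oplus\varepsilon$. The Lie algebra of $\Gal_{F^+}/\Gamma'$ is reductive and acts semi-simply on $\ad(1)$. It has no invariants, by purity. Hence $H^1(\Gal_{F^+}/\Gamma',\ad(1))=0$, and there is $\gamma'\in\Gamma'$ with $c(\gamma')\ne0$.

The Zariski closure of $\rho(\Gal_{F(\zeta_{p^\infty})})$ is reductive, so the semi-simple $\rho(\gamma)$ are dense in it. By irreducibility they span the matrix algebra. So one of them has an eigenprojector $e$ with $\tr(e\,c(\gamma'))\ne0$. Then either $\gamma$ or $\gamma'\gamma$ works.
\end{proof}

Let $m_i$ be the rank of $e_i$ and $\alpha_i$ the corresponding eigenvalue. Choose a finite Galois extension $F_0/F^+$, unramified outside $S$ and containing $F(\zeta_{2p})$, such that $\rho(\Gal_{F_0})$ is pro-$p$. Let $\Gamma_0$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $F_0$ unramified outside $S$.

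For $N\ge1$, choose distinct places $v_{1,N},\dots,v_{d,N}\notin S$, split in $F$ and of norms $q_{i,N}\equiv1\pmod{p^N}$. Define $\Gamma_N$ like $\Gamma_0$, but allowing ramification at these places. By Chebotarev's theorem we can arrange that there are Frobenius lifts $\phi_{i,N}\in\Gamma_N$ whose images in $\Gamma_0$ tend to $\gamma_i$. Let $\iota_{i,N}$ be the generator of the corresponding inertia group given by a fixed generator of $\Z_p(1)$.

Let $\cG^+$ be the free profinite product of the groups $\Gal_{F_v^+}$, $v\in S$, and of the free group on letters $g_1,\dots,g_s,\iota_1,\dots,\iota_d$. Map $\cG^+$ to $\Gamma_N$ by sending the $g_j$ to fixed elements of $\Gal_{F^+}$ that generate $\Gamma_0$, and $\iota_i$ to $\iota_{i,N}$. This map is surjective, by Frattini's argument. Its composite with $\Gamma_N\to\Gamma_0$ does not depend on $N$. Let $\cG$ be the kernel of $\cG^+\to\Gal(F/F^+)$. Let $R_\cG$ be the universal deformation ring of the determinant of $\cG$ given by $\overline\rho$. It is noetherian \cite{Ch}.

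Let $U_0(N)\subset U$ be parahoric of type $(m_i,n-m_i)$ at $v_{i,N}$. Let $U_1(N)$ be the kernel of the map $U_0(N)\to(\Z/p^N)^d$ given by the determinants of the first blocks. Fix a lattice in $W$. Let $M^{(N)}$ be the $\co$-dual of the unit ball of $\widehat S(U_1(N),W)_{\overline\rho}$, and let $M$ be the same module at level $U$. The ring $R_\cG$ acts on these modules through the Hecke algebras. The ring $\Lambda:=\co[[\Z_p^d]]$ acts through the diamond operators $\langle\iota_i\rangle$; let $\fa$ be its augmentation ideal.

Arithmetic stabilizers are finite and embed in $H$, so they are trivial. Hence $M^{(N)}$ is finite free over $\co[(\Z/p^N)^d][[H]]$, and $M^{(N)}/\fa$ is the module of level $U_0(N)$.

Fix $i$ and $N$, and drop them from the notation. Let $\pi$ be an irreducible smooth representation of $\GL_n(F_v^+)$. Then $\pi^{U_1}$ is the space of invariants in its Jacquet module for $\GL_m\times\GL_{n-m}$, and has dimension at most $n!$. The constituents that contribute have the form $\pi'\otimes\pi''$, with $\pi''$ spherical and $\pi'$ a twist of a spherical representation.

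Let $f'(X)$ be the monic Hecke polynomial of degree $m$ that gives the characteristic polynomial of $\phi$ on the part of the parameter coming from $\pi'$. Up to signs and powers of $q$, its coefficients are the operators $[U_1\mathrm{diag}(\varpi1_j,1_{n-j})U_1]$ for $j\le m$, so they are integral. The characteristic polynomial of $\phi$ factors as $f'f''$. Put
\[
\vartheta_{i,N}:=\Res\big(f'(X),f''(X)\big)\Res\big(f'(qX),f''(X)\big)\Res\big(f'(X),f''(qX)\big).
\]

\begin{lemma}\label{inertia}
For $g\in\Gal_F$, the following operators vanish on $M^{(N)}$:
\[
\vartheta_{i,N}^{n!}\tr\big(g(\iota-1)f'(\phi)\big),\qquad \vartheta_{i,N}^{n!}\tr\big(g(\iota-\langle\iota\rangle)f''(\phi)\big).
\]
\end{lemma}

\begin{proof}
Classical forms are dense, so we may work on $\pi^{U_1}$ for a local component $\pi$ of an automorphic representation. The factor $\vartheta_{i,N}^{n!}$ kills the part where $\vartheta_{i,N}$ is nilpotent. Suppose that $\vartheta_{i,N}\ne0$ on a constituent $\pi'\otimes\pi''$. Then the cuspidal supports of $\pi'$ and $\pi''$ are disjoint and not linked. So $\pi=\pi'\times\pi''$, and $\pi'\otimes\pi''$ is a direct summand of the Jacquet module. By local-global compatibility, the Galois representation at $v$ is a direct sum of two pieces. They are killed by $f'(\phi)$ and $f''(\phi)$ respectively, and $\iota$ acts on them by $\langle\iota\rangle$ and by $1$.
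\end{proof}

\subsection{Patching}
Fix a non-principal ultrafilter $\mathfrak F$ on the integers $N$. Limits, and the words ``almost all'', refer to $\mathfrak F$. Put
\[
M_\infty:=\varprojlim_J\prod\nolimits_{\mathfrak F}M^{(N)}/JM^{(N)},
\]
where $J$ runs over the open two-sided ideals of $\Lambda[[H]]$ and $\prod_{\mathfrak F}$ is the ultraproduct. Each term is flat, hence free, over the finite local ring $\Lambda[[H]]/J$. So $M_\infty$ is the completion of a free $\Lambda[[H]]$-module, possibly of infinite rank. In particular it is $\Lambda$-flat, and $M_\infty/\fa$ is given by the same construction at level $U_0(N)$. As in \cite{CEG}, the group $G_\Sigma$ acts compatibly on $M_\infty$.

Let $\underline a$ be variables standing for the coefficients of $f'_1,\dots,f'_d$. Put
\[
\mathcal R:=R_\cG[[\Z_p^d]][\underline a],\qquad \mathcal R^*:=\big(\prod\nolimits_{\mathfrak F}R_\cG[[\Z_p^d]]\big)[\underline a].
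\]
The ring $\mathcal R^*$ acts on $M_\infty$, commuting with $G_\Sigma$. Taking limits gives a retraction $\mathcal R^*\to\mathcal R$. Let $x$ be the $E$-point of $\mathcal R$ given by $\rho$, by $\fa=0$ and by $f'_i=(X-\alpha_i)^{m_i}$. Put $\vartheta:=p\prod_i(\vartheta_{i,N})_N\in\mathcal R^*$. Since $q_{i,N}\to1$, we have $\vartheta(x)\ne0$.

Consider modules with compatible actions of $\co[[H]]$, $G_\Sigma$ and $\mathcal R^*$. Call a map of such modules an \emph{isogeny} if its kernel and cokernel are killed by a power of $\vartheta$. An isogeny has an inverse up to a power of $\vartheta$.

\begin{proposition}\label{patch}
For $k\ge1$, the module $M_\infty/\fa^k$ is isogenous to a module $M_k$ which is finite free over $\co[[H]]$. This module is a successive extension of $\mathrm{rk}_\co(\Lambda/\fa^k)$ copies of $M_1$. The ring $\mathcal R^*$ acts on it continuously, through a quotient of $\mathcal R$ that is finite over $R_\cG[[\Z_p^d]]$. Finally, $M_1$ is the base change of $M$ to a finite free $R_\cG$-algebra that is \'etale at $x$.
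\end{proposition}

\begin{proof}
Let $\mathcal A\subset\mathcal B$ be the invariants of $S_n$ and of $S':=S_m\times S_{n-m}$ in $\co[\Z^n]$. Let $\mathrm{res}\in\mathcal B$ be the resultant of the two universal factors. We claim that for every $\co[\Z^n\rtimes S_n]$-module $Y$, the map
\begin{equation}\label{iw}
\mathcal B\otimes_{\mathcal A}Y^{S_n}\longrightarrow Y^{S'}
\end{equation}
has kernel and cokernel killed by a fixed power of $p\cdot\mathrm{res}$ (compare \cite[\S\S2--3]{Th}). For the regular module, (\ref{iw}) is the natural map $\mathcal B\otimes_{\mathcal A}\co[\Z^n]\to\prod_{S'\backslash S_n}\co[\Z^n]$. This is an isomorphism after inverting $\mathrm{res}$, because $\mathcal B[1/\mathrm{res}]$ is \'etale over $\mathcal A$. The general case follows from a free presentation, since $\mathcal B$ is free over $\mathcal A$ and taking invariants is exact up to $n!$-torsion.

Now let $Y$ be the module patched at Iwahori level at the $v_{i,N}$. The $q_{i,N}$ tend to $1$, and so do suitable square roots. By Bernstein's presentation, the Iwahori--Hecke algebras therefore act on $Y$ through $\co[(\Z^n\rtimes S_n)^d]$. The pull-back and trace maps identify $M$ and $M_\infty/\fa$ with the invariants in $Y$ of $S_n^d$ and of $\prod_i(S_{m_i}\times S_{n-m_i})$, up to bounded $p$-torsion. Indeed, their composites are the orders of these groups and the sums of their elements.

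The $i$-th copy of $\mathcal A$ acts through the characteristic polynomial of $(\phi_{i,N})_N$, and $\mathcal B$ is generated over it by the coefficients of $f'_i$. Applying (\ref{iw}) for each $i$ gives an isogeny
\[
M_1:=M\otimes_{\otimes_i\mathcal A_i}\big(\textstyle\bigotimes_i\mathcal B_i\big)\longrightarrow M_\infty/\fa .
\]

By flatness, $M_\infty/\fa^{k+1}$ is an extension of $M_\infty/\fa^k$ by $(\fa^k/\fa^{k+1})\otimes M_\infty/\fa$. Pull this extension back along an isogeny $M_k\to M_\infty/\fa^k$, and push it out along an isogeny $M_\infty/\fa\to M_1$. The result is $M_{k+1}$.

The maximal ideal $\fm$ of $R_\cG[[\Z_p^d]]$ acts topologically nilpotently on $M_1$, hence on $M_k$. Modulo each power of $\fm$, this ring agrees with its ultrapower. So the action on $M_k$ factors through $\mathcal R$. The $\underline a$ are integral because $f'_i$ divides a characteristic polynomial on $M_1$.
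\end{proof}

Let $\co_\infty$ be the completion of $\mathcal R[1/p]$ at $x$, divided by the ideal generated by the image of $\mathrm{Ann}_{\mathcal R^*}(M_\infty)$. It carries a deformation of $\rho$ as a representation of $\cG$. Let $\Pi_k$ be the free Banach representation dual to $M_k$. As $\vartheta(x)\neq0$, the functors of Prop.~\ref{jac} turn isogenies into isomorphisms. So we can define
\[
\cM_w:=\varprojlim_k\cM_w(\Pi_k),\qquad \cM(N):=\varprojlim_k\cM(N,\Pi_k).
\]
These are modules over $\co_\infty\widehat\otimes\,\widehat\co_{\mathcal T,1}$. Let $\widehat\Lambda$ be the $\fa$-adic completion of $\Lambda[1/p]$.

\begin{corollary}\label{functor}
$\cM_w$ is finite free over $\widehat\Lambda\widehat\otimes R$, and $\cM_w/(\kappa)=\cM(M_P(w\cdot\lambda))$. The functor $\cM$ is exact. We have $\cM(\sL(w\cdot\lambda))\ne0$ if and only if $\Hom_{G_\Sigma}(I(w,\tau),\widehat\Pi(\rho)_{\an})\ne0$.
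\end{corollary}

\begin{proof}
For $l\le k$, the modules $M_k/\fa^l$ and $M_l$ are isogenous. Hence $\cM_w(\Pi_k)/\fa^l=\cM_w(\Pi_l)$, and likewise for $\cM(N,-)$. By Prop.~\ref{jac}(2), the $R$-rank of $\cM_w(\Pi_k)$ is $\mathrm{rk}_\co(\Lambda/\fa^k)$ times that of $\cM_w(\Pi_1)$. So $\cM_w(\Pi_k)$ is free over $(\Lambda/\fa^k)\otimes R$. Exactness passes to inverse limits of finite-dimensional spaces. By Nakayama's lemma, $\cM(N)\ne0$ if and only if $\cM(N,\Pi_1)\ne0$. By \'etaleness at $x$, the latter space is $\cM(N,\widehat S(U,W)_{\overline\rho})$. Now apply Prop.~\ref{jac}(4).
\end{proof}

\begin{proposition}\label{tangent}
The restriction map from the tangent space of $\co_\infty$ to $H^1(K,\ad)$ has kernel of dimension at most $\dim\mathrm{Sel}$.
\end{proposition}

\begin{proof}
Let $\mathcal K_N$ be the kernel of $\cG^+\to\Gamma_N$. Let $\mathcal K_\infty$ be the closed normal subgroup formed by the limits of sequences $k_N\in\mathcal K_N$. By compactness, an open subgroup containing $\mathcal K_\infty$ contains $\mathcal K_N$ for almost all $N$. For such a sequence and $g\in\cG$, the element $(\tr(gk_N)-\tr g)_N$ kills $M_\infty$. So the representation over $\co_\infty$ is trivial on $\mathcal K_\infty$. In the same way, it inherits the polarization.

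A tangent vector thus gives a deformation $(1+\epsilon\xi)\rho$, where $\xi$ is a continuous cocycle of $\cG^+/\mathcal K_\infty$ with values in $\ad$. At a place above $p$ outside $\Sigma$, the class of $\xi$ lies in $H^1_g$. This follows from Lem.~\ref{closure}(3), applied to the image of $R_\cG$ in the product of the Hecke algebras of all the levels $U_1(N)$.

Let $\phi_i\in\cG$ be the limit of chosen lifts of the $\phi_{i,N}$, so that $\rho(\phi_i)=\rho(\gamma_i)$. As $\vartheta$ is a unit of $\co_\infty$, Lem.~\ref{inertia} gives
\[
\xi(\iota_i)=b_ie_i,\qquad\text{where }\langle\iota_i\rangle=1+\epsilon b_i .
\]
By Hensel's lemma, $\xi$ also determines the $f'_i$. Hence the class of $\xi$ determines the tangent vector.

Suppose now that $\xi$ is trivial at $\Sigma$, and let $c$ be a cocycle whose class is in $\mathrm{Sel}^*$. It factors through $\Gamma_0$. After scaling, $\xi$ and $c$ take values in dual stable lattices. Fix $l\ge1$. For almost all $N$, the cocycle $\xi\bmod p^l$ factors through $\Gamma_N$, so the local invariants of $\xi\cup c$ add up to $0$ in $\co/p^l$.

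The invariants at $S$ vanish, since the local conditions are orthogonal. Those at infinity are killed by $2$. At $v_{i,N}$ the class $c$ is unramified, and the invariant is $\tr(\xi(\iota_i)c(\phi_{i,N}))$ up to a fixed sign. Letting $N$ and then $l$ grow, we obtain
\[
\sum_ib_i\tr(e_ic(\gamma_i))=0\qquad\text{for all }c\in\mathrm{Sel}^* .
\]
By Lem.~\ref{gamma}, all the $b_i$ vanish. The $\iota_{i,N}$ generate $\ker(\Gamma_N\to\Gamma_0)$ as a closed normal subgroup. So $\xi\bmod p^l$ factors through $\Gamma_0$ for every $l$, and the class of $\xi$ comes from $\mathrm{Sel}$.
\end{proof}

\subsection{Families of Galois representations}
Let $T_w$ be the image of $\co_\infty\widehat\otimes\,\widehat\co_{\mathcal T,1}$ in $\End(\cM_w)$, and let $T$ be its image in $\prod_wT_w$. These rings carry a deformation of $\rho_p$ and a character $\delta=(\delta_j)$.

Berger's functor \cite{Be} from Weil--Deligne representations to $(\varphi,\Gamma)$-modules with $t$ inverted is fully faithful, and its image is stable under subobjects. It sends $\WD(\rho_p)$ to $D_{\rig}(\rho_p)[1/t]$. Let $D_j$ be the de Rham $(\varphi,\Gamma)$-module of weight $0$ attached to $\tau_j$. By (\ref{MF}), the $D_j[1/t]$ are absolutely simple and pairwise non-isomorphic. Given deformations $(\rho_A,\delta_A)$ of $(\rho_p,1)$ over an artinian local ring $A$, a \emph{$\tau$-filtration} is a filtration of $D_{\rig}(\rho_A)[1/t]$ with graded pieces isomorphic to $D_j(\delta_{A,j})[1/t]$, $j=1,\dots,r$.

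\begin{proposition}\label{family}
Suppose that $T\ne0$.

(1) Over each artinian quotient of $T$ there is a unique $\tau$-filtration. In particular, $\tau$ is a refinement.

(2) Over $T_w$, the Sen polynomial at $\sigma$ is $\prod_i\big(X+h_{\sigma,w_\sigma^{-1}(i)}-\kappa_{\sigma,j(i)}\big)$.

(3) Over each artinian quotient of $T/\mathrm{Ann}\,\cM(\sL(\lambda))$, the deformation of $\rho_p$ is de Rham.
\end{proposition}

\begin{proof}
\emph{Step 1: locally algebraic vectors.} Fix an irreducible algebraic representation $V$ of $\mathbf G$ and a principal congruence subgroup $H'\subset H$. Let $\mathfrak Z$ be the Bernstein centre of level $H'$ over $E$. Choose generators $\underline b$ of $\mathfrak Z$ that are divisible by $p$ as integral Hecke operators of weight $V$. Let $A_V$ be the image of $R_\cG[[\underline b]]$ acting on the classical forms of weight $V$ and of all the levels $H'U_1(N)$. This ring is reduced, and its automorphic points are Zariski dense.

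By Lem.~\ref{closure}, at every closed point of $A_V[1/p]$ the representation of $\Gal_K$ is de Rham with the weights of $V$. Moreover, its semi-simplified Weil--Deligne representation is the one given by the point of $\mathfrak Z$. The kernel of $R_\cG[[\underline b]]\to A_V$ kills $M_\infty\otimes_{\co[[H']]}V$. So, after multiplication by a power of $\vartheta$, it kills $\Hom_{H'}(V,\Pi_k)$. Taking $V=\sL(\lambda)$ and $H'$ small, we get (3) from Lem.~\ref{closure}(3).

\emph{Step 2: a reduced space containing the support.} Let $\cU$ be an affinoid neighbourhood of $\rho$ in $(\Spf R_\cG)^{\rig}$ that carries a free family of absolutely irreducible representations. Fix $C$ large. Call $(z,\delta)\in\cU\times\cW$ \emph{regular} if:
\begin{itemize}
\item $\delta$ has $C$-large weight $\chi$;
\item $\rho_z|_{\Gal_K}$ is de Rham with Hodge--Tate weights $h_{\sigma,w_\sigma^{-1}(i)}-\chi_{\sigma,j(i)}$;
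\item its Weil--Deligne representation has constituents $\tau_j\otimes\delta_j^{\mathrm{sm}}$, where $\delta^{\mathrm{sm}}$ is the smooth part of $\delta$.
\end{itemize}
Let $Y_w$ be the reduced Zariski closure of the regular points. We claim that its ideal kills $\cM_w$.

Fix $k$. In the support of $\mathcal J_w(\Pi_k)$, take a neighbourhood of $(x,1)$ as in Prop.~\ref{jac}(1), which lies over $\cU\times\cW$ and on which $\vartheta$ is invertible. We may take its base in weight space connected. The $C$-large weights are Zariski dense in this base. So it suffices to treat the fibre of the sheaf at such a weight $\chi$.

Let $\cW_\chi$ be the fibre of $\cW$, and put $V=\sL(w\cdot\lambda+\chi)$. By Prop.~\ref{jac}(3) and Step 1, the fibre of the sheaf is a module on
\[
(\Spf A_V)^{\rig}\times_{\Spec\mathfrak Z}\cW_\chi .
\]
Here $\cW_\chi\to\Spec\mathfrak Z$ sends $\delta$ to the cuspidal support with parameter $\bigoplus_j\tau_j\otimes\delta_j^{\mathrm{sm}}$. We have $\mathrm{val}(\delta_j^{\mathrm{sm}}(p))=-\sum_\sigma\chi_{\sigma,j}$, so the summands have distinct slopes. The map is therefore \'etale, and the fibre product is reduced. All its points over $\cU$ are regular, which proves the claim. Part (2) follows, because it holds at the regular points.

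\emph{Step 3: a filtration on a modification of $Y_w$.} We use the method of \cite[\S6.3]{KPX}; see also \cite{Bg} and \cite[App.~A]{BD}. Let $D$ be the $(\varphi,\Gamma)$-module over $Y_w$.

At a regular point, the slopes of the $\tau_j\otimes\delta_j^{\mathrm{sm}}$ increase with $j$ and are far apart, so there is no monodromy. Weak admissibility then forces the sum of the first $j$ of them to carry the smallest Hodge--Tate weights at each $\sigma$. Thus the fibre of $D$ has a filtration whose $j$-th graded piece contains $t^aD_j(\delta_j)$ with torsion cokernel, for an $a$ independent of the point. Put
\[
\mathcal D_j:=t^aD_j(\delta_j)\otimes\bigotimes_{i<j}\det\big(t^aD_i(\delta_i)\big),\qquad l_j:=1+\sum_{i<j}n_i .
\]
At a regular point, $\Hom(\mathcal D_j,\wedge^{l_j}D)$ is non-zero. It is one-dimensional, since $\mathcal D_j[1/t]$ is the only constituent of smallest slope of $\wedge^{l_j}D[1/t]$.

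By finiteness and base change for $(\varphi,\Gamma)$-cohomology \cite[\S4.4]{KPX}, these $\Hom$ spaces are given, after any base change, by the kernel of a map of vector bundles $\mathcal V_j\to\mathcal V'_j$ on $Y_w$. The kernels are lines over a dense Zariski open set. Let $Y'$ be the closure of their graph in $\prod_j\mathbb P(\mathcal V_j)$. It is reduced, and $Y'\to Y_w$ is proper and birational. Locally on $Y'$ we obtain maps $\beta_j:\mathcal D_j\to\wedge^{l_j}D$ that vanish at no point. By simplicity, $\beta_j[1/t]$ is injective with saturated image at every point. So it is split injective, as a map of modules, over every artinian point of $Y'$.

The map $\cF_\bullet\mapsto(\det\cF_{j-1}\wedge\cF_j)_j$ is a closed embedding of the partial flag variety into a product of Grassmannians. The maximal minors of the $\beta_j$ satisfy its equations at a dense set of points, hence identically. So over every artinian point of $Y'$, the $\beta_j$ define a flag in $D[1/t]$ with graded pieces $D_j(\delta_j)[1/t]$.

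\emph{Step 4: descent.} Since $T\ne0$, some $Y_w$ contains $(\rho,1)$. By Step 3, $\tau$ is a refinement. Consider the functor of $\tau$-filtrations on artinian local algebras over $O:=\widehat\co_{\cU\times\cW,(\rho,1)}$ with residue field $E$. There are no non-zero maps between graded pieces of different indices, so each value of the functor has at most one element.

The functor commutes with fibre products $A_1\times_{A_0}A_2$ in which $A_1\to A_0$ is surjective. Indeed, the two filtrations agree over $A_0$, and their graded pieces are glued by scalars in $A_0^\times$, which lift to $A_1$. By Schlessinger's criterion, the functor is pro-represented by a quotient $O/\mathfrak i$.

By Step 3, and after enlarging $E$ as needed, $\mathfrak i$ vanishes in the completed local ring of $Y'$ at every point above $(\rho,1)$. The completed local ring of $Y_w$ embeds in the product of these rings, by the theorem on formal functions. By Step 2, $\mathfrak i$ vanishes in every $T_w$, hence in $T$.
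\end{proof}

\section{Local-global compatibility}
In \S\ref{sec:support} and \S\ref{sec:cycles} we assume $T\neq0$. So $\tau$ is a refinement; put $w_x:=w^{\alg}(\tau)$.

\subsection{The support}\label{sec:support}
We recall the varieties of \cite{BHS,BD}. View $\mathbf B$ as the stabilizer of a standard filtration with jumps $h_{\sigma,i}$, and $\mathbf G/\mathbf P$ as the variety of flags $\cF$ with graded pieces of ranks $n_j$. Let $C_w\subset\mathbf G/\mathbf P$ be the Schubert cell on which $\mathrm{gr}_j\cF$ has jumps $\{h_{\sigma,w_\sigma^{-1}(i)}\mid j(i)=j\}$. It has codimension $\ell(w)$, and $C_v\subset\overline C_w$ if and only if $w\le v$.

Let $X$ be the scheme of pairs $(\cF,\nu)\in\mathbf G/\mathbf P\times\ub$ such that $\nu$ preserves $\cF$ and acts on each $\mathrm{gr}_j\cF_\sigma$ by a scalar $\kappa_{\sigma,j}$. Over $C_w$ it is a vector bundle, of total dimension $\dim\mathbf G/\mathbf P+\dim R$. Let $X_w$ be the reduced closure of this bundle. The locus $\kappa=0$ in $X$ is the union of the conormal varieties $Z_v$ of the $\overline C_v$.

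We use Fontaine's functor $D_{\mathrm{pdR}}$, for which see \cite[\S3]{BHS}. For an artinian deformation of $\rho_p$, it gives a free module with a nilpotent operator $\nu$ and a $\nu$-stable full Hodge flag. The deformation is de Rham if and only if $\nu=0$. The eigenvalues of $\nu$ on the graded pieces of the Hodge flag are the infinitesimal parts of the corresponding Sen weights. A $\tau$-filtration gives a $\nu$-stable flag $\cF$, and $\nu$ acts on $\mathrm{gr}_j\cF_\sigma$ by the $\sigma$-weight of $\delta_j$.

Choose a basis of $D_{\mathrm{dR}}(\rho_p)$ adapted to both flags. Let $T^\square$ be the $T$-algebra that classifies lifts of this basis adapted to the Hodge flag. It is formally smooth of relative dimension $\dim\ub$. Base change to $T^\square$ is indicated by a superscript $\square$. By Prop.~\ref{family}(1), we get a local homomorphism of $R$-algebras
\[
\widehat\co_{X,x_0}\longrightarrow T^\square,\qquad x_0=(\cF_0,0),\quad\cF_0\in C_{w_x}.
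\]
Put $e:=d+\dim\ub-\dim\mathbf G/\mathbf P$.

\begin{proposition}\label{full}
This homomorphism extends to a surjection $\mathcal S:=\widehat\co_{X,x_0}[[y_1,\dots,y_e]]\to T^\square$. If $\cM_w\ne0$, then $w\le w_x$, and the surjection induces an isomorphism of domains
\[
\widehat\co_{X_w,x_0}[[y_1,\dots,y_e]]\xrightarrow{\ \sim\ }T_w^\square .
\]
\end{proposition}

\begin{proof}
We bound the relative tangent space of $T^\square$ over $X$. Let $\fp_0\subset\ug$ be the stabilizer of $\cF_0$. Take a de Rham deformation of $\rho_p$ over $E[\epsilon]$. By (\ref{MF}), $\cF_0$ lifts uniquely to a Weil-stable flag in its Weil--Deligne representation. The position of this flag relative to the Hodge flag defines a linear map
\[
H^1_g(K,\ad)\longrightarrow\ug/(\fp_0+\ub).
\]
This map is surjective. Indeed, we may keep the Weil--Deligne representation constant and deform the Hodge flag arbitrarily, because an extension of weakly admissible modules is weakly admissible.

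The character $\delta$ is determined by the Galois deformation, through the determinants of the graded pieces of the filtration. So the tangent space of $T$ embeds in that of $\co_\infty$. A relative tangent vector has $\nu=0$ and constant $\cF$. Its image in $H^1(K,\ad)$ therefore lies in the kernel of the displayed map. For a given tangent vector of $T$, the bases that make $\cF$ constant form a torsor under $\fp_0\cap\ub$, if there are any. By Prop.~\ref{tangent}, the relative tangent space has dimension at most
\[
\dim\mathrm{Sel}+\dim H^1_g(K,\ad)-\dim\ug/(\fp_0+\ub)+\dim(\fp_0\cap\ub).
\]
By (\ref{BK}) and (\ref{GW}), this equals $d+\dim\fp+\dim\ub-\dim\ug=e$. The surjection follows.

By Prop.~\ref{family}(2), over $T_w^\square$ the operator $\nu$ acts by $\kappa_{\sigma,j(i)}$ on the graded piece with jump $h_{\sigma,w_\sigma^{-1}(i)}$. Invert the $\kappa_{\sigma,j}-\kappa_{\sigma,j'}$ for $j\ne j'$. Then both flags split along the eigenspaces of $\nu$, so these equations define $X_w$ as a scheme. Since $T_w^\square$ has no $R$-torsion, it is a quotient of $\widehat\co_{X_w,x_0}[[y_1,\dots,y_e]]$. If it is non-zero, then $x_0\in X_w$, so $w\le w_x$.

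A cocharacter of $\mathbf B$ contracts an open cell of $\mathbf G/\mathbf P$ to $\cF_0$. Combined with a high power of the scaling of $\nu$, it contracts an affine neighbourhood of $x_0$ in $X_w$ to $x_0$. So $\widehat\co_{X_w,x_0}$ is the completion of a positively graded domain, and is itself a domain. By Cor.~\ref{functor}, both rings in the statement have dimension $d+\dim R+\dim\ub$. Hence the surjection between them is an isomorphism.
\end{proof}

\subsection{Cycles}\label{sec:cycles}
For $w\le v$ in $\sW^P$, let $e_{w,v}$ be the multiplicity of the system of parameters $\kappa$ in the local ring of $X_w$ along $Z_v$. We put $e_{w,v}=0$ if $Z_v\not\subset X_w$. Note that $e_{v,v}=1$.

The cycle $\sum_ve_{w,v}[Z_v]$ is the characteristic cycle of the standard perverse sheaf on $C_w$. To see this, restrict $\kappa$ to the line through an ample character of $\mathbf P$, with coordinate $s$. The fibre of $X_w$ at $s\neq0$ is the conormal bundle of $C_w$ translated by $s\,d\log f$. Here $f$ is the $\mathbf B$-semi-invariant section that cuts out the boundary of $C_w$. Its limit at $s=0$ is the characteristic cycle, by \cite[Thm.~3.2]{Gi}.

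In the Grothendieck group, write $[\sL(w\cdot\lambda)]=\sum_{w'\ge w}a_{w,w'}[M_P(w'\cdot\lambda)]$. By the Kazhdan--Lusztig character formula \cite[Ch.~12]{HTT}, the same coefficients express the intersection complex of $\overline C_w$ in terms of standard sheaves. Its characteristic cycle is therefore $\sum_{w',v}a_{w,w'}e_{w',v}[Z_v]$. Schubert varieties of type $A$ are smooth in codimension at most two: the Kazhdan--Lusztig polynomials equal $1$ there, and rational smoothness implies smoothness \cite{De}. Hence, for $w<v$ with $\ell(v)-\ell(w)\le2$,
\begin{equation}\label{KL}
a_{w,v}=(-1)^{\ell(v)-\ell(w)},\qquad\sum_{w\le w'\le v}a_{w,w'}e_{w',v}=0 .
\end{equation}

\begin{proposition}\label{nonzero}
If $\cM(\sL(\lambda))\ne0$, then $\cM(\sL(v\cdot\lambda))\ne0$ for every $v\le w_x$ in $\sW^P$.
\end{proposition}

\begin{proof}
For $w\le w_x$, let $r_w$ be the generic rank of $\cM_w^\square$ over the domain $\widehat\co_{X_w,x_0}[[y_1,\dots,y_e]]$. By hypothesis and Prop.~\ref{full}, $r_1>0$. For $v\le w_x$ we have $x_0\in Z_v$. Choose a generic point $\eta_v$ of the preimage of $Z_v$ in $\Spec\mathcal S$.

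The sequence $\kappa$ is regular on $\cM_w^\square$, and $\Spec\mathcal S\to X$ is flat with regular fibres. So for $w\le v$, the module $\cM_w^\square/(\kappa)$ has length $r_we_{w,v}$ at $\eta_v$. For $w\not\le v$, it vanishes there. By Cor.~\ref{functor}, the length of $\cM(\sL(w\cdot\lambda))^\square$ at $\eta_v$ is
\[
n_{w,v}=\sum_{w\le w'\le v}a_{w,w'}\,r_{w'}\,e_{w',v}\ \ge0 .
\]

We show that $r_v=r_1$ by induction on $\ell(v)$. By the induction hypothesis and (\ref{KL}),
\[
n_{w,v}=(-1)^{\ell(v)-\ell(w)}(r_v-r_1)\qquad\text{if }w<v\text{ and }\ell(v)-\ell(w)\le2 .
\]
Suppose that $\ell(v)=1$. By Prop.~\ref{family}(3), the entries of $\nu$ kill $\cM(\sL(\lambda))^\square$. They do not all vanish at $\eta_v$. So $n_{1,v}=0$, and $r_v=r_1$. Suppose that $\ell(v)\ge2$. Then there are elements $w<v$ of $\sW^P$ of lengths $\ell(v)-1$ and $\ell(v)-2$. They give $r_v\le r_1$ and $r_v\ge r_1$.

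Finally, $n_{v,v}=r_v=r_1>0$.
\end{proof}

\subsection{The socle}\label{sec:proof}
\begin{proof}[Proof of Thm.~\ref{main}]
Let $\tau'$ be any ordering. By Cor.~\ref{functor}, Prop.~\ref{family}(1) and Prop.~\ref{full},
\begin{equation}\label{nec}
\Hom_{G_\Sigma}\big(I(w,\tau'),\widehat\Pi(\rho)_{\an}\big)\ne0\ \Longrightarrow\ \tau'\text{ is a refinement and }w\le w^{\alg}(\tau').
\end{equation}
Since $C(w,\tau)$ is a quotient of $I(w,\tau)$, this proves the ``only if'' part.

The monodromy operator joins every linked pair of constituents. Otherwise we would get a non-zero map $\WD(\rho_p)\to\WD(\rho_p)(1)$, contrary to genericity. So the refinements are exactly the orderings that induce one particular orientation $o$ of the linked pairs.

Let $\tau$ be a refinement. By local-global compatibility, $\widehat\Pi(\rho)$ contains $\pi\otimes\sL(\lambda)$, where $\pi$ is an irreducible quotient of $i_{G_\Sigma}(\tau')$ for some ordering $\tau'$. By (\ref{nec}), $\tau'$ induces $o$. Therefore $\pi$ is also a quotient of $i_{G_\Sigma}(\tau)$, and $\cM(\sL(\lambda))\ne0$ for the ordering $\tau$.

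Let $w\le w^{\alg}(\tau)$. By Prop.~\ref{nonzero} and Cor.~\ref{functor}, there is a non-zero map $I(w,\tau)\to\widehat\Pi(\rho)_{\an}$. So some constituent $\cF_{\overline Q}^{G_\Sigma}(\overline\sL_w,\pi')$ embeds in $\widehat\Pi(\rho)_{\an}$. This constituent is a quotient of $I(w,\tau')$, for a reordering $\tau'$ of $\tau$ within the blocks of $Q$. By (\ref{nec}), $\tau'$ induces $o$, as does $\tau$. Hence $\pi'=\pi_Q(\tau)$, and the constituent is $C(w,\tau)$.
\end{proof}

\begin{corollary}\label{cor}
Let $\rho$ be as in Conj.~\ref{conj}. Suppose that $\rho$ is semi-stable at some place of $F$ above $p$ that is unramified over $\Q$. Then Conj.~\ref{conj} holds for $\rho$.
\end{corollary}

\begin{proof}
Over $\overline E$, the commutant of $\rho(\Gal_{F(\zeta_{p^\infty})})$ is a sum of characters $\eta$ of $\Gal(F(\zeta_{p^\infty})/F)$, and the trivial character occurs once. Each $\eta$ satisfies $\rho\cong\rho\otimes\eta$, so it has finite order. At the given place, $\eta$ is semi-stable because it occurs in $\ad\rho$; hence it is unramified there. That place is totally ramified in $F(\zeta_{p^\infty})$, so $\eta=1$. The commutant therefore consists of the scalars, and Thm.~\ref{main} applies.
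\end{proof}

\begin{example}
Let $\rho$ be as in Thm.~\ref{main}, with $n=4$ and $K=\Q_p$. Suppose that $\WD(\rho_p)$ has two constituents of dimension $2$ and non-zero monodromy. Then $\rho_p$ is neither trianguline nor potentially crystalline. It has a single refinement $\tau$, in which $\tau_1$ is the kernel of the monodromy. The six elements $w\in\sW^P$ correspond to the pairs $(a',b')=(w^{-1}(1),w^{-1}(2))$ with $a'<b'$. Let $h_a<h_b$ be the Hodge jumps on $\tau_1$. Then $C(w,\tau)$ embeds in $\widehat\Pi(\rho)_{\an}$ if and only if $a'\le a$ and $b'\le b$.
\end{example}

\end{document}
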